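\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,bm,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\bh}{\bm{h}}
\newcommand{\bp}{\bm{p}}
\newcommand{\bq}{\bm{q}}
\newcommand{\bg}{\bm{g}}
\newcommand{\bj}{\bm{j}}
\newcommand{\be}{\bm{e}}
\newcommand{\bff}{\bm{f}}
\newcommand{\bl}{\bm{\ell}}
\newcommand{\bB}{\bm{B}}
\newcommand{\bG}{\bm{G}}
\newcommand{\bM}{\bm{M}}
\newcommand{\bU}{\bm{U}}
\newcommand{\bV}{\bm{V}}
\newcommand{\bZ}{\bm{Z}}
\newcommand{\bphi}{\bm{\phi}}
\newcommand{\bpsi}{\bm{\psi}}
\newcommand{\bom}{\bm{\omega}}
\newcommand{\Uh}{\bm{U}^{\rm hi}}
\newcommand{\Ul}{\bm{U}^{\rm lo}}
\newcommand{\ua}{\bm{u}^{\rm a}}
\newcommand{\Id}{{\bf I}}
\newcommand{\p}{\partial}
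\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{A thin rod falling in Navier--Stokes flow turns broadside:\\ an error bound for the Khayat--Cox law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A thin rod released in a viscous fluid slowly turns until it falls broadside. Khayat and Cox computed the torque responsible for this in 1989, by matched asymptotics for a steady flow. We derive the resulting law of rotation from the time-dependent Navier--Stokes equations coupled to rigid motion, at any fixed Reynolds number based on the length of the rod. For a rod of radius $\epsilon$, the error in the inclination is $O(\abs{\log\epsilon}^{-1/2})$, uniformly for all time. The proof carries the variational comparison of Mori and Ohm for rigid fibers in Stokes flow over to a fluid with inertia.
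\end{abstract}

\section{Introduction}
The orientation of a long body falling through a viscous fluid is a classical question in the theory of sedimentation. For a thin homogeneous rod, experiments show that the axis turns until it is horizontal \cite{JM,NB}. We wish to deduce this, together with the rate of turning, from the equations of motion.

We choose units in which the half-length of the rod and the density and viscosity of the fluid all equal one. The rod has radius $\epsilon$ and density $\varrho>1$. At time $t$ it occupies the set $\Sigma(t)$, with center $\bh(t)$ and unit axis $\bp(t)$ (see Section \ref{geometry}). With the hydrostatic pressure removed, the equations are
\begin{equation}\label{NS}
\begin{aligned}
&\p_t\bu+\bu\cdot\nabla\bu-\Delta\bu+\nabla P=0,\qquad {\rm div}\,\bu=0 &&\text{in }\R^3\setminus\Sigma(t),\\
&\bu=\dot\bh+\bom\times(\bx-\bh) &&\text{on }\p\Sigma(t),\\
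&m\ddot\bh=\bm F+\int_{\p\Sigma}\bm\sigma\bm n\,dS,\qquad \frac{d}{dt}(\bm J\bom)=\int_{\p\Sigma}(\bx-\bh)\times\bm\sigma\bm n\,dS, &&\dot\bp=\bom\times\bp ,
\end{aligned}
\end{equation}
with $\bu\to0$ at infinity. Here $\bm\sigma=\nabla\bu+\nabla\bu^{\rm T}-P\Id$, the normal $\bm n$ points into the fluid, and $m$ and $\bm J$ are the mass and the inertia tensor of the rod. Fluid and rod start from rest, with $\bh(0)=0$ and $\bp(0)=\bp_0$. We write the weight minus the buoyancy as
\[
\bm F=8\pi W\delta\,\bg,\qquad \delta:=\frac1{\abs{\log\epsilon}},
\]
where $\bg$ is the unit vector pointing down and $W>0$ is fixed.

If the inertia of the fluid is neglected, the rod does not turn at all. To leading order in $\delta$ it then falls with the velocity \cite{Batchelor}
\begin{equation}\label{Vdef}
\bV(\bp)=W(\Id+\bp\bp^{\rm T})\bg .
\end{equation}
Thus $W$ is the Reynolds number of the broadside fall. We do not assume that it is small.

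Cox \cite{Cox} showed that weak fluid inertia exerts a torque on a translating body. Khayat and Cox \cite{KC} computed this torque for a slender body at arbitrary $W$, by matching a Stokes flow near each cross section to an outer Oseen flow. Balancing their torque against the Stokes resistance to rotation predicts that $\bp(t)\approx\bar\bp(\delta t)$, where
\begin{equation}\label{KClaw}
\frac{d\bar\bp}{d\tau}=\bG(\bar\bp),\quad \bar\bp(0)=\bp_0,\qquad \bG(\bp):=-\Omega(\zeta)\,(\bg-\zeta\bp),\quad \zeta:=\bp\cdot\bg .
\end{equation}
The function $\Omega$ may be written as
\begin{equation}\label{Omega}
\Omega(\zeta)=\frac{3W}{8}\int_0^2(2-\sigma)\Big[e^{-\gamma_-}-e^{-\gamma_+}+\frac\lambda2\sum_\pm\big(E(\gamma_\pm)-e^{-\gamma_\pm}\big)\Big]\,d\sigma,
\end{equation}
where
\[
E(\gamma)=\frac{1-e^{-\gamma}}{\gamma},\qquad \lambda=\frac{\bV\cdot\bp}{\abs{\bV}}=\frac{2\zeta}{\sqrt{1+3\zeta^2}},\qquad \gamma_\pm=\frac\sigma2\abs{\bV}(1\pm\lambda),\qquad \abs{\bV}=W\sqrt{1+3\zeta^2}.
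\]
We call \eqref{KClaw} the \emph{Khayat--Cox law}. It is a standard model for settling fibers \cite{NB,LG,Roy}, and the underlying theory is still being extended \cite{JRSK}. Its derivation is formal. It also assumes that the flow is at each instant the steady flow past a rod of frozen orientation.

The rigorous theory of \eqref{NS} has so far not reached the reorientation. Steady falls exist by the work of Weinberger \cite{Weinberger} and Serre \cite{Serre}, and Serre also constructed global weak solutions. The closest result is due to Galdi and Vaidya \cite{GV}. At small Reynolds number, and provided that a certain torque coefficient does not vanish, they show that a fore-aft symmetric body of revolution can translate steadily only with its axis vertical or horizontal. Their stability analysis is quasi-steady; see also the survey \cite{GaldiSurvey}. Large-time results for the evolution problem concern a body without gravity \cite{EMT}, or a ball \cite{Hishida}, whose orientation plays no role.

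On the slender body side, the available error bounds are for a fluid without inertia. Mori, Ohm and Spirn \cite{MOS1,MOS2} treat a prescribed force density, and Mori and Ohm \cite{MO} treat a rigid loop under a prescribed force and torque. H\"ofer, Prange and Sueur \cite{HPS} derive the leading-order dynamics of curved rigid filaments in a steady Stokes fluid. To our knowledge, \eqref{KClaw} has not been derived from \eqref{NS} for any $W$, and no solution of \eqref{NS} has been shown to turn broadside.

We prove the following. Weak solutions and the strong energy inequality are defined in Section \ref{variational}.

\begin{theorem}\label{main}
Fix $W>0$ and $\varrho>1$. There exist $\epsilon_0>0$ and $C$ with the following property. Let $\epsilon<\epsilon_0$, let the rod be as in Section \ref{geometry}, and let $\bp_0$ be any unit vector. Then \eqref{NS} has a global weak solution such that, for every $t\ge0$,
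\begin{equation}\label{main1}
\int_t^{t+1/\delta}\abs{\dot\bp-\delta\,\bG(\bp)}\,dt'\le C\delta^{1/2},\qquad
\delta\int_t^{t+1/\delta}\abs{\dot\bh-\bV(\bp)}\,dt'\le C\delta .
\end{equation}
The same bounds hold for every weak solution that satisfies the strong energy inequality. For all of these solutions:
\begin{enumerate}
\item[(i)] For each $\tau_0>0$, we have $\abs{\bp(t)-\bar\bp(\delta t)}\le C_1\delta^{1/2}$ for $0\le t\le\tau_0/\delta$, where $C_1=C_1(W,\varrho,\tau_0)$.
\item[(ii)] If $\abs{\bp_0\cdot\bg}\le\zeta_0<1$, then
\begin{equation}\label{main2}
\sup_{t\ge0}\,\abs{\bp(t)\cdot\bg-\bar\bp(\delta t)\cdot\bg}\le C_2\abs{\log\epsilon}^{-1/2},
\end{equation}
and $\abs{\bp(t)\cdot\bg}\le C_2(e^{-c\delta t}+\delta^{1/2})$ for all $t\ge0$. Here $C_2$ and $c>0$ depend only on $W$, $\varrho$ and $\zeta_0$.
\end{enumerate}
\end{theorem}

Thus a sufficiently thin rod that is not released vertically turns broadside in a time of order $\abs{\log\epsilon}$, at the predicted rate, and stays nearly broadside forever. The theorem does not assert convergence to an exact steady fall as $t\to\infty$ with $\epsilon$ fixed, and we do not claim that the exponent $1/2$ is optimal.

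Our starting point is the method of \cite{MO}. There the rigid fiber is compared with an intermediary flow that carries a prescribed force density. The difference is estimated in energy, and a trace inequality that costs only $\abs{\log\epsilon}^{1/2}$ turns the energy bound into a bound for the rigid velocities. Here the angular velocity to be identified is itself only of size $\delta$, so the energy norm of the error must be $o(\delta^{3/2})$. This accuracy must also persist for all time, although the rod leaves behind an ever longer wake. We reach accuracy $\delta^2$ with an intermediary flow that is steady at short wavelengths and remembers the past trajectory at long wavelengths. We also use three classical devices: orthogonal projection onto fields that are rigid on a particle, as in Luke \cite{Luke}, Leray's relative energy inequality \cite{Leray}, and Schonbek's Fourier splitting \cite{Schonbek}.

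\subsection{Outline of the proof of Theorem \ref{main}}\label{outline}
Let $\mc R=\mc R(\bh,\bp)$ be the space of divergence-free fields in $H^1(\R^3)$ that are rigid motions on the rod. Let $\Pi$ be the orthogonal projection onto $\mc R$ for the $H^1$ inner product $\langle\cdot,\cdot\rangle_1$. For $\bphi\in\mc R$ we define $\bv_\phi$ and $\bq_\phi\perp\bp$ by
\[
\bphi(\bh+s\bp)=\bv_\phi+s\bq_\phi,\qquad \abs{s}\le1 .
\]
The solution $\bu$, extended rigidly into the rod, has $\bv_u=\dot\bh$ and $\bq_u=\dot\bp$.

We first study a static problem. Consider a line force density $\bj(s)=\bj_0+s\bj_1$ with $\bj_1\perp\bp$, and put $\abs{\bj}=\abs{\bj_0}+\abs{\bj_1}$. Define $\bB_j\in\mc R$ by
\begin{equation}\label{Bdef}
\langle\bB_j,\bphi\rangle_1=\bm\mu_j(\bphi):=\int_{-1}^1\bj(s)\cdot\bphi(\bh+s\bp)\,ds\qquad\text{for all }\bphi\in\mc R .
\end{equation}
This is the mobility problem for the rod, with a zeroth-order term added to the Stokes operator. The following lemma uses the Sobolev norms $\norm{\cdot}_m$ and the local dual norms $[\,\cdot\,]_m$ of Section \ref{geometry}.

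\begin{lemma}\label{mobility}
Let $\bM=\frac1{4\pi}(\Id+\bp\bp^{\rm T})$. Then
\[
\norm{\bB_j}_1^2=\frac1\delta\int_{-1}^1\bj\cdot\bM\bj\,ds+O(\abs{\bj}^2),\qquad
[(1-\Delta)\bB_j-\bm\mu_j]_{5/4}\le C\delta^{1/2}\abs{\bj}.
\]
\end{lemma}

Next we define the intermediary flow. Let $\bB=\bB_j$ for the constant density $\bj=4\pi W\delta\bg$, and let $\bff=(1-\Delta)\bB$. Then $\bff$ is divergence-free, and $\bff(\bphi)=\bm F\cdot\bv_\phi$ for $\bphi\in\mc R$. Fix a smooth radial function $\chi$ with $\chi(\bm\xi)=1$ for $\abs{\bm\xi}\le1$ and $\chi(\bm\xi)=0$ for $\abs{\bm\xi}\ge2$. Along the trajectory $(\bh(t),\bp(t))$ of a given weak solution, we set $\bU=\Uh+\Ul$, where
\begin{equation}\label{Udef}
\begin{aligned}
-\Delta\Uh-\bV(\bp)\cdot\nabla\Uh&=(1-\chi(D))\bff,\\
\p_t\Ul-\Delta\Ul&=\chi(D)\bff,\qquad \Ul(0)=0 .
\end{aligned}
\end{equation}
Both equations are solved on $\R^3$ by the Fourier transform. The main estimate says that the rigid projection of $\bU$ stays close to the true flow.

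\begin{lemma}\label{comparison}
Let $\epsilon$ be small. For every weak solution satisfying the strong energy inequality, the difference $\bw=\bu-\Pi\bU$ satisfies
\begin{equation}\label{west}
\int_t^{t+1}\norm{\bw}_1^2\,dt'\le C\big(\delta^4+\delta^2e^{-ct}\big)\qquad\text{for all }t\ge0 .
\end{equation}
Moreover, there exists a global weak solution for which \eqref{west} holds.
\end{lemma}

It remains to compute the rotation of $\Pi\bU$ and to determine its sign.

\begin{lemma}\label{rotation}
If \eqref{west} holds, then $\abs{\bq_{\Pi U}-\delta\,\bG(\bp)}\le C\big(\delta^{3/2}+\delta(1+t)^{-1}\big)$ for all $t\ge0$.
\end{lemma}

\begin{lemma}\label{sign}
For every $W>0$, the function $\Omega$ is smooth and odd on $[-1,1]$ and positive on $(0,1]$, and $\Omega'(0)>0$.
\end{lemma}

Lemma \ref{mobility} yields the trace inequality $\abs{\bq_w}\le C\delta^{-1/2}\norm{\bw}_1$. Since $\dot\bp=\bq_{\Pi U}+\bq_w$, Lemmas \ref{comparison} and \ref{rotation} then identify $\dot\bp$ with an averaged error of order $\delta^{3/2}$. Lemma \ref{sign} prevents this error from accumulating in the inclination.

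Section \ref{framework} sets up the variational framework. We prove Lemma \ref{mobility} in Section \ref{sec:mob}, Lemma \ref{comparison} in Section \ref{sec:comp}, and Lemma \ref{rotation} in Section \ref{sec:rot}. Section \ref{sec:law} contains the proof of Lemma \ref{sign} and completes the proof of Theorem \ref{main}.

\section{Geometry and variational framework}\label{framework}

\subsection{Rod geometry and norms}\label{geometry}
The rod with center $\bh$ and axis $\bp$ is
\[
\Sigma=\{\bh+s\bp+\by\;:\;\abs{s}\le1,\ \by\perp\bp,\ \abs{\by}\le\epsilon a(s)\}.
\]
We assume that $a$ is even, that $1-\abs{s}\le a(s)\le1$, and that $\p\Sigma$ is smooth. The profile $a$ may depend on $\epsilon$. Prolate spheroids and cylinders with rounded ends are examples. Constants $C$ and $c$ may depend on $W$ and $\varrho$, but not on $\epsilon$, $a$ or time. We always take $\epsilon$ small.

All velocity fields and test fields are divergence-free. We write $\norm{\cdot}_m$ for the norm of $H^m(\R^3)$ with Fourier weight $(1+\abs{\bm\xi}^2)^{m/2}$. Let $\mc O$ be the ball of radius $3$ about $\bh$, and set
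\[
\abs{\bz}_m=\norm{\bz}_{H^m(\mc O)},\qquad \abs{\bz}_*=\inf_{\bm c\in\R^3}\abs{\bz-\bm c}_{5/4}.
\]
For a linear functional $\bl$ on smooth divergence-free fields, set
\[
[\bl]_m=\sup\{\abs{\bl(\bz)}\;:\;\abs{\bz}_m\le1\}.
\]
We identify $\bl$ with the divergence-free distribution that represents it, so that $\norm{\bl}_{-m}\le C[\bl]_m$. With this convention, Fourier multipliers applied to $\bl$ include the Leray projection $\mathbb P$. Since $H^{5/4}(\R^2)\subset C^{1/4}(\R^2)$, we have $[\bm\mu_j]_{5/4}\le C\abs{\bj}$.

\subsection{Variational form of \eqref{NS}}\label{variational}
Let $\rho=\varrho$ in $\Sigma(t)$ and $\rho=1$ elsewhere.

\begin{definition}
A weak solution consists of a locally Lipschitz trajectory $(\bh,\bp)$ and a field $\bu\in C_{\rm w}([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1)$. They take the prescribed initial values, and for almost every $t$ they satisfy $\bu\in\mc R(\bh,\bp)$, $\bv_u=\dot\bh$ and $\bq_u=\dot\bp$. In addition,
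\begin{equation}\label{weak}
\Big[\int\rho\,\bu\cdot\bphi\Big]_{t_1}^{t}=\int_{t_1}^t\Big(\int\rho\,\bu\cdot(\p_t\bphi+\bu\cdot\nabla\bphi)-\int\nabla\bu:\nabla\bphi+\bm F\cdot\bv_\phi\Big)dt'
\end{equation}
for all $t_1<t$ and all $\bphi\in L^\infty_{\rm loc}(H^1)$ with $\p_t\bphi\in L^2_{\rm loc}(L^2)$ and $\bphi(t')\in\mc R(\bh(t'),\bp(t'))$.
\end{definition}

Spatial integrals without a domain are over $\R^3$. By the usual cutoff and mollification, it is equivalent to require \eqref{weak} for smooth, compactly supported test fields in the frame of the body. We say that the \emph{energy inequality holds from time $t_1$} if
\begin{equation}\label{energy}
\frac12\int\rho\abs{\bu(t)}^2+\int_{t_1}^t\norm{\nabla\bu}_0^2\,dt'\le\frac12\int\rho\abs{\bu(t_1)}^2+\int_{t_1}^t\bm F\cdot\dot\bh\,dt'\qquad\text{for all }t>t_1 .
\end{equation}
The \emph{strong energy inequality} means that \eqref{energy} holds for $t_1=0$ and for almost every $t_1>0$. We use the following existence result.

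\begin{theorem}[Serre \cite{Serre}]\label{serre}
For any initial position of the body, and any divergence-free initial velocity in $L^2(\R^3)$ that is rigid on the body, there is a global weak solution for which the energy inequality holds from the initial time.
\end{theorem}

To follow the rod, let $\bom_\perp=\bp\times\dot\bp$, and let $Q(t)$ be the rotation solving $\dot Q=\bom_\perp\times Q$, $Q(0)=\Id$. Put $T_t\bz(\bx)=Q\bz(Q^{\rm T}(\bx-\bh))$. Since the rod is a body of revolution, $T_t$ maps $\mc R(0,\bp_0)$ isometrically onto $\mc R(\bh(t),\bp(t))$. Therefore the derivative
\[
D_t:=T_t\,\p_t\,T_t^{-1}=\p_t+\mc L,\qquad \mc L\bz=\big(\dot\bh+\bom_\perp\times(\bx-\bh)\big)\cdot\nabla\bz-\bom_\perp\times\bz,
\]
commutes with $\Pi$ and $\Delta$. The operator $\mc L$ is antisymmetric and preserves divergence-free fields. We measure the departure from the Stokes motion by
\[
\beta(t):=\abs{\dot\bh-\bV(\bp)}+\abs{\dot\bp}.
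\]
By duality,
\begin{equation}\label{Lbound}
[\mc L\bl]_{m+1}\le C(1+\beta)[\bl]_m,\qquad [(\mc L-\bV(\bp)\cdot\nabla)\bl]_{m+1}\le C\beta[\bl]_m .
\end{equation}

\subsection{Basic inequalities}\label{ineq}
The first lemma expresses the small capacity of the rod. It is proved in Appendix \ref{app}.

\begin{lemma}[Extension]\label{ext}
Let $\bz$ be divergence-free in $\mc O$. There are divergence-free fields $\bz^\sharp$ and $\widetilde\bz$ on $\R^3$, both equal to $\bz$ on $\Sigma$, such that
\[
\norm{\bz^\sharp}_1\le C\abs{\bz}_1,\qquad\norm{\widetilde\bz}_1\le C\delta^{1/2}\abs{\bz}_{5/4}.
\]
\end{lemma}

We call $\bl\in H^{-1}$ a \emph{load} if $\bl(\bz)=0$ whenever $\bz=0$ on $\Sigma$. By Lemma \ref{ext}, every load satisfies
\begin{equation}\label{load}
[\bl]_1\le C\norm{\bl}_{-1},\qquad[\bl]_{5/4}\le C\delta^{1/2}\norm{\bl}_{-1}.
\end{equation}
Let $\mc C=I-\Pi$. Both $(1-\Delta)\bB_j$ and $(1-\Delta)\mc C\bz$ are loads.

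\begin{lemma}[Correction to a rigid motion]\label{corr}
Let $\bl=(1-\Delta)\mc C\bz$. Then
\begin{equation}\label{corr1}
\norm{\mc C\bz}_1\le C\delta^{1/2}\abs{\bz}_*,\qquad \norm{\mc C\bz}_{3/4}+[\bl]_{5/4}\le C\delta\abs{\bz}_* .
\end{equation}
If $\bz$ and the rod depend on time, and $A=\abs{D_t\bz}_*+(1+\beta)\abs{\bz}_*$, then
\begin{equation}\label{corr2}
\norm{\p_t\mc C\bz}_0\le C\delta^{1/2}A,\qquad\norm{\p_t\mc C\bz}_{-1/4}+[\p_t\bl]_{9/4}\le C\delta A .
\end{equation}
\end{lemma}

\begin{proof}
Let $\widetilde\bz$ be the extension of $\bz-\bm c$ from Lemma \ref{ext}. Then $\bz-\widetilde\bz\in\mc R$, so $\mc C\bz=\mc C\widetilde\bz$. This gives the first bound in \eqref{corr1}, and \eqref{load} gives the second. Next,
\[
\p_t\bl=(1-\Delta)\mc CD_t\bz-\mc L\bl .
\]
Apply \eqref{corr1} to $\bz$ and to $D_t\bz$, and use \eqref{load} and \eqref{Lbound} with $m=1$ and $m=5/4$. We obtain $[\p_t\bl]_2\le C\delta^{1/2}A$ and $[\p_t\bl]_{9/4}\le C\delta A$, which give \eqref{corr2}.
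\end{proof}

The kernel of $e^{\sigma\Delta}\chi(D)\mathbb P$ is the unsteady Stokes kernel at time $1+\sigma$, convolved with a Schwartz function. Its derivatives of order $n$ are therefore bounded by $C_n(1+\sigma+\abs{\bx}^2)^{-(3+n)/2}$. Its columns are divergence-free, so
\begin{equation}\label{kernel}
\abs{\nabla^ne^{\sigma\Delta}\chi(D)\bl\,(\bx)}\le C_n[\bl]_{5/4}\,\big(1+\sigma+\abs{\bx-\bh}^2\big)^{-(3+n)/2}.
\end{equation}

Finally, we record a vector potential that vanishes on the axis. Take $\bh=0$. For a smooth divergence-free $\bz$, the Poincar\'e homotopy formula for the contraction onto the axis shows that ${\rm curl}\,\bpsi[\bz]=\bz$, where
\begin{equation}\label{potential}
\bpsi[\bz](s\bp+\by)=\int_0^1\big(\bp\bp^{\rm T}+\theta(\Id-\bp\bp^{\rm T})\big)\big(\bz(s\bp+\theta\by)\times\by\big)\,d\theta .
\end{equation}

\section{Proof of Lemma \ref{mobility} and its consequences}\label{sec:mob}
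We bound the energy of $\bB_j$ from above with a trial force and from below with a trial velocity.

\begin{proof}[Proof of Lemma \ref{mobility}]
Take $\bh=0$ and $\abs{\bj}=1$, and write $m_j=\int_{-1}^1\bj\cdot\bM\bj\,ds$.

\emph{Upper bound.} We spread $\bj$ over the surface of the double cone contained in $\Sigma$:
\[
\bm\mu_j^\epsilon(\bz)=\frac1{2\pi}\int_{-1}^1\int_{S^1}\bj(s)\cdot\bz\big(s\bp+\epsilon(1-\abs s)\be\big)\,d\be\,ds,
\]
where $S^1$ is the unit circle orthogonal to $\bp$. This is a load, and it agrees with $\bm\mu_j$ on $\mc R$. Hence $\bB_j=\Pi\bm A$ with $\bm A=(1-\Delta)^{-1}\bm\mu_j^\epsilon$.

The kernel $\mc G$ of $(1-\Delta)^{-1}\mathbb P$ differs from the Stokeslet
\[
\mc S(\bx)=\frac1{8\pi}\Big(\frac{\Id}{\abs{\bx}}+\frac{\bx\bx^{\rm T}}{\abs{\bx}^3}\Big)
\]
by a bounded function, because the difference of their symbols is integrable. Let $\bx,\bx'$ be the points of the cone with parameters $(s,\be)$ and $(s',\be')$. Put
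\[
b=\epsilon(1-\abs s)\abs{\be-\be'},\qquad R=\big((s-s')^2+b^2\big)^{1/2}.
\]
We have $\bx-\bx'=(s-s')\bp+\epsilon(1-\abs s)(\be-\be')+O(\epsilon\abs{s-s'})$, and so
\[
\mc G(\bx-\bx')=\frac{\bM}{2R}+O\Big(1+\frac b{R^2}+\frac\epsilon R\Big).
\]
Moreover $\bj(s')=\bj(s)+O(R)$, $\int_\R bR^{-2}ds'=\pi$, and
\[
\int_{-1}^1\frac{ds'}R=\log\frac{1-s^2}{b^2}+O(1)=\frac2\delta+O\big(1+\abs{\log(1-\abs s)}+\abs{\log\abs{\be-\be'}}\big).
\]
The last error is integrable in $(s,\be,\be')$. Integrating $\bj(s)\cdot\mc G(\bx-\bx')\bj(s')$ gives
\begin{equation}\label{upper}
\norm{\bm A}_1^2=\delta^{-1}m_j+O(1).
\end{equation}

\emph{Lower bound.} Let $\bz$ be the rigid motion with $\bz(s\bp)=\bM\bj(s)$ and with angular velocity orthogonal to $\bp$. Let $d$ be the distance to the segment $[-1,1]\bp$. Choose $\eta=\eta(d)$ equal to $\abs{\log\epsilon}$ for $d\le\epsilon$, to $\log(1/d)$ for $2\epsilon\le d\le1/2$, and to $0$ for $d\ge1$, with $\abs{\eta'}\le C/d$ and $\abs{\eta''}\le C/d^2$. The field
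\[
\bphi={\rm curl}(\eta\,\bpsi[\bz])=\eta\bz+\nabla\eta\times\bpsi[\bz]
\]
equals $\delta^{-1}\bz$ on $\Sigma$. Thus $\bphi\in\mc R$ and $\bm\mu_j(\bphi)=\delta^{-1}m_j$. Since $\abs{\bpsi[\bz]}\le Cd$ on the support of $\eta$,
\[
\abs{\bphi}\le C(1+\abs{\log d}),\qquad\abs{\nabla\bphi}\le C\big(1+\abs{\log d}+d^{-1}\mathbf 1_{d\ge\epsilon}\big).
\]
Consequently $\norm{\bphi}_0\le C$, and the regions $\abs s>1$, $d<2\epsilon$ and $d>1/2$ contribute $O(1)$ to $\norm{\nabla\bphi}_0^2$.

In the remaining region $d=r:=\abs{\by}$. Split $\bz(s\bp)=\bz_\parallel+\bz_\perp$ into its parts along and across $\bp$. Formula \eqref{potential} gives $\nabla\bphi=\nabla_y\bphi_0+O(1+\abs{\log r})$, where
\[
\bphi_0=\big(\log\tfrac1r-\tfrac12\big)\bz_\parallel+\big(\log\tfrac1r-1\big)\bz_\perp+\frac{\by\,(\by\cdot\bz_\perp)}{r^2}.
\]
A direct computation gives
\[
\abs{\nabla_y\bphi_0}^2=\frac{\abs{\bz_\parallel}^2+2\abs{\bz_\perp}^2}{r^2}=\frac{\bj\cdot\bM\bj}{2\pi r^2}.
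\]
Thus $\norm{\bphi}_1^2=\delta^{-1}m_j+O(1)$, and
\[
\norm{\bB_j}_1^2\ge2\bm\mu_j(\bphi)-\norm{\bphi}_1^2\ge\delta^{-1}m_j-C .
\]

Together with \eqref{upper} and $\bB_j=\Pi\bm A$, this proves the first claim. It also shows that $\norm{\bm A-\bB_j}_1^2=\norm{\bm A}_1^2-\norm{\bB_j}_1^2\le C$. By \eqref{load},
\[
[\bm\mu_j^\epsilon-(1-\Delta)\bB_j]_{5/4}\le C\delta^{1/2}.
\]
Finally, the embedding $H^{5/4}(\R^2)\subset C^{1/4}$, applied on each cross section, gives $[\bm\mu_j^\epsilon-\bm\mu_j]_{5/4}\le C\epsilon^{1/4}$.
\end{proof}

Write $\bm\mu=\bm\mu_{\bh,\bp}$ for the line force $\bm\mu_j$ with $\bj=4\pi W\bg$, and define
\[
\mc Q\bz=\frac32(\Id-\bp\bp^{\rm T})\int_{-1}^1s\,\bz(\bh+s\bp)\,ds .
\]
Part (i) of the next corollary is the counterpart, for a straight rod, of the velocity bound in \cite[Section 3]{MO}.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(i)] For $\bphi\in\mc R$, we have $\abs{\bv_\phi}+\abs{\bq_\phi}\le C\delta^{-1/2}\norm{\bphi}_1$.
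\item[(ii)] For $\bz\in H^{5/4}$, we have $\abs{\bv_{\Pi z}}+\abs{\bq_{\Pi z}}\le C\abs{\bz}_{5/4}$ and $\abs{\bq_{\Pi z}-\mc Q\bz}\le C\delta^{1/2}\abs{\bz}_{5/4}$.
\item[(iii)] We have $\bq_B=0$ and $\abs{\bv_B-\bV(\bp)}\le C\delta$. Moreover,
\[
[\bff]_1\le C\delta^{1/2},\qquad[\bff]_{5/4}\le C\delta,\qquad[\bff-\delta\bm\mu]_{5/4}\le C\delta^{3/2}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
For $\bphi\in\mc R$,
\[
2\bj_0\cdot\bv_\phi+\tfrac23\bj_1\cdot\bq_\phi=\bm\mu_j(\bphi)=\langle\bB_j,\bphi\rangle_1 ,
\]
and (i) follows from $\norm{\bB_j}_1\le C\delta^{-1/2}\abs{\bj}$. Taking $\bphi=\Pi\bz$, the right side equals
\[
\langle\bB_j,\bz\rangle_1=\bm\mu_j(\bz)+O(\delta^{1/2}\abs{\bj}\abs{\bz}_{5/4}),
\]
which gives (ii).

The map $\bphi\mapsto\bphi(2\bh-\cdot)$ preserves $\mc R$, the inner product and $\bm\mu$. Hence $\bB$ is even about $\bh$, and $\bq_B=0$. The estimate for $\bv_B$ follows by polarizing the energy formula of Lemma \ref{mobility}, since $4\pi W\bM\bg=\bV(\bp)$. The bounds on $\bff$ follow from Lemma \ref{mobility} and \eqref{load}.
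\end{proof}

\section{Navier--Stokes versus intermediary description of the fall}\label{sec:comp}
In this section we prove Lemma \ref{comparison}. Fix a weak solution and write
\[
\bZ=\bU-\bB,\qquad\ua=\Pi\bU=\bB+\Pi\bZ=\bU-\mc C\bZ,\qquad\bw=\bu-\ua .
\]
The point of subtracting $\bB$ is that $\bZ$ is regular across the rod, uniformly in $\epsilon$.

\subsection{Bounds for the intermediary flow}
\begin{lemma}\label{Ubounds}
The intermediary flow satisfies $\p_t\bU-\Delta\bU=\bff+\bm R$, where
\begin{align}
&\norm{\bm R}_{-1/4}\le C\delta\beta,\qquad\norm{\Uh}_{3/4}\le C\delta,\qquad\norm{\Uh}_1\le C,\qquad\norm{\p_t\Uh}_0\le C(1+\beta),\label{Uhi}\\
&\norm{\nabla^n\Ul}_{L^\infty}+\norm{\nabla^n\p_t\Ul}_{L^\infty}\le C_n\delta,\label{Ulo}\\
&\abs{\bZ}_{5/4}\le C\delta,\qquad\abs{D_t\bZ}_{5/4}\le C\delta(1+\beta).\label{Zb}
\end{align}
\end{lemma}

\begin{proof}
We have $\Uh=m_V(D)\bff$ and $\bZ=n_V(D)\bff+\Ul$, where $\bV=\bV(\bp)$ and
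\[
m_V(\bm\xi)=\frac{1-\chi(\bm\xi)}{\abs{\bm\xi}^2-i\bV\cdot\bm\xi},\qquad n_V(\bm\xi)=m_V(\bm\xi)-\frac1{1+\abs{\bm\xi}^2}.
\]
These symbols satisfy
\[
\abs{m_V}\le C(1+\abs{\bm\xi})^{-2},\qquad\abs{n_V}+\abs{\nabla_Vm_V}\le C(1+\abs{\bm\xi})^{-3}.
\]
The load $T_t^{-1}\bff$ belongs to the fixed rod $\Sigma(0)$ and depends linearly on $Q^{\rm T}\bg$. So $D_t\bff$ is the load obtained from $\bff$ on replacing $\bg$ by $-\bom_\perp\times\bg$. Corollary \ref{cor}(iii) gives $[D_t\bff]_1\le C\delta^{1/2}\beta$ and $[D_t\bff]_{5/4}\le C\delta\beta$. Also $\abs{\dot\bV}\le C\beta$. By \eqref{Udef},
\[
\bm R=\p_t\Uh+\bV\cdot\nabla\Uh=m_V(D)\big(D_t\bff-(\mc L-\bV\cdot\nabla)\bff\big)+\dot\bV\cdot(\nabla_Vm_V)(D)\bff .
\]
Now \eqref{Uhi} follows from \eqref{Lbound} and Corollary \ref{cor}(iii).

Next, apply \eqref{kernel} to
\begin{equation}\label{duhamel}
\Ul(t)=\int_0^te^{\sigma\Delta}\chi(D)\bff(t-\sigma)\,d\sigma .
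\end{equation}
Since $(1+\sigma)^{-3/2}$ is integrable, this gives the first bound in \eqref{Ulo}. The equation for $\Ul$ gives the second.

Finally, $T_t^{-1}n_V(D)T_t=n_{Q^{\rm T}V}(D)$, and so
\[
D_t\big(n_V(D)\bff\big)=n_V(D)D_t\bff+(\dot\bV-\bom_\perp\times\bV)\cdot(\nabla_Vm_V)(D)\bff .
\]
Hence $\norm{n_V(D)\bff}_{7/4}\le C\delta$ and $\norm{D_t(n_V(D)\bff)}_{7/4}\le C\delta\beta$. With \eqref{Ulo}, this proves \eqref{Zb}.
\end{proof}

Lemma \ref{corr} and \eqref{Zb} give
\begin{equation}\label{CZ}
\norm{\mc C\bZ}_{3/4}\le C\delta^2,\qquad\norm{\p_t\mc C\bZ}_{-1/4}\le C\delta^2(1+\beta).
\end{equation}
The other two bounds of that lemma, with \eqref{Uhi} and \eqref{Ulo}, give
\begin{equation}\label{crude}
\abs{\ua}_1\le C,\qquad\abs{\p_t\ua}_0\le C(1+\beta).
\end{equation}
The function $\beta$ is locally bounded, and on bounded time intervals $\Ul$ and $\p_t\Ul$ are bounded in every $H^m(\R^3)$. So $\ua$ is an admissible test field in \eqref{weak}. Applying Corollary \ref{cor} to the three terms of $\bu=\bB+\Pi\bZ+\bw$, we obtain
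\begin{equation}\label{beta}
\beta\le C\big(\delta+\delta^{-1/2}\norm{\bw}_1\big)\qquad\text{for almost every }t .
\end{equation}

We will run a continuity argument on the nondecreasing, continuous function\[
N(T)=\sup_{0\le t\le T}\Big(\int_{\max(t-1,0)}^t\norm{\bw}_1^2\,dt'\Big)^{1/2}.
\]
The next lemma controls the wake. It relies on the fact that the rod keeps descending.

\begin{lemma}\label{wake}
If $N(T)\le\delta^{3/4}$, then $\norm{\Ul(t)}_{L^{24/11}}+\norm{\Ul(t)}_{L^4}\le C\delta$ for $t\le T$.
\end{lemma}

\begin{proof}
By \eqref{beta}, the integral of $\beta$ over any interval in $[0,T]$ of length at most one is bounded by $C\delta^{1/4}\le W/2$. Since $\dot\bh\cdot\bg\ge W-\beta$,
\[
(\bh(t)-\bh(t'))\cdot\bg\ge\tfrac W2(t-t'-1)\qquad\text{for }0\le t'\le t\le T .
\]
So for every $\bx$ and every $R\ge1$, the times $t'\le T$ with $\abs{\bx-\bh(t')}\le R$ lie in an interval of length $CR$. By \eqref{kernel} and \eqref{duhamel}, we have $\abs{\Ul(t)}\le C\delta\sum_AI_A$, where $A$ runs over $1,2,4,\dots$ and
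\[
I_A(\bx)=\int_{\{0\le\sigma\le t,\ A\le1+\sigma<2A\}}\big(A+\abs{\bx-\bh(t-\sigma)}^2\big)^{-3/2}\,d\sigma .
\]
The preceding observation gives $\norm{I_A}_{L^\infty}\le CA^{-1}$, and Minkowski's inequality gives $\norm{I_A}_{L^{6/5}}\le CA^{3/4}$. Therefore $\norm{I_A}_{L^q}^q\le CA^{21/10-q}$ for $q\ge6/5$. The norms $\norm{I_A}_{L^q}$ are summable in $A$ when $q>21/10$, which includes both exponents in the statement.
\end{proof}

Since $H^{3/4}\subset L^4$, it follows that
\begin{equation}\label{L4}
\norm{\ua}_{L^4}\le C\delta\qquad\text{on }[0,T],\ \text{ if }N(T)\le\delta^{3/4}.
\end{equation}
We will also use that $\abs{\Sigma}\le2\pi\epsilon^2$. By the H\"older and Sobolev inequalities,
\begin{equation}\label{small}
\norm{\bz}_{L^2(\Sigma)}\le C\epsilon^{2/3}\abs{\bz}_1,\qquad\norm{\bz}_{L^3(\Sigma)}\le C\epsilon^{1/3}\abs{\bz}_1 .
\end{equation}

\subsection{Energy estimate for the difference}
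Let $\mc H(t)=\frac12\int\rho\abs{\bw(t)}^2$.

\begin{lemma}\label{relative}
Suppose that $N(T)\le\delta^{3/4}$ and that the energy inequality holds from time $t_1$. Then, for $t_1\le t\le T$,
\[
\mc H(t)+\int_{t_1}^t\norm{\nabla\bw}_0^2\,dt'\le\mc H(t_1)+C\int_{t_1}^t\big(\delta^2+\delta^{1/2}\norm{\bw}_1\big)\norm{\bw}_1\,dt' .
\]
\end{lemma}

\begin{proof}
From \eqref{energy} subtract \eqref{weak} with $\bphi=\ua$, and add the transport identity
\[
\frac12\frac d{dt}\int\rho\abs{\ua}^2=\int\rho\,\ua\cdot(\p_t\ua+\bu\cdot\nabla\ua).
\]
This gives $\mc H(t)+\int_{t_1}^t\norm{\nabla\bw}_0^2\,dt'\le\mc H(t_1)+\int_{t_1}^t\mc J\,dt'$, where
\[
\mc J=\bm F\cdot\bv_w-\int\nabla\ua:\nabla\bw-\int\rho\,\bw\cdot(\p_t\ua+\bu\cdot\nabla\ua).
\]
Since $\bw\in\mc R$, we have $\bff(\bw)=\bm F\cdot\bv_w$ and $\langle\mc C\bZ,\bw\rangle_1=0$. Inserting $\ua=\bU-\mc C\bZ$ and the equation for $\bU$, we find
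\[
\mc J=-\bm R(\bw)+\int(\p_t\mc C\bZ-\mc C\bZ)\cdot\bw+\int\ua\cdot(\bu\cdot\nabla\bw)-(\varrho-1)\int_\Sigma\bw\cdot(\p_t\ua+\ua\cdot\nabla\ua).
\]
In the last term we used that $\nabla\ua$ is antisymmetric on $\Sigma$, so that $\bw\cdot(\bw\cdot\nabla\ua)=0$ there.

By \eqref{Uhi} and \eqref{CZ}, the first two terms are bounded by $C(\delta\beta+\delta^2)\norm{\bw}_1$. By \eqref{L4}, the third is bounded by $C\delta(\delta+\norm{\bw}_1)\norm{\bw}_1$. By \eqref{crude} and \eqref{small}, the fourth is bounded by $C\epsilon^{1/3}(1+\beta)\norm{\bw}_1$. We conclude with \eqref{beta}.
\end{proof}

\subsection{Long wavelengths}
The dissipation in Lemma \ref{relative} does not control the long wavelengths of $\bw$. We estimate these by duality.

\begin{lemma}\label{low}
If $N(T)\le\delta^{3/4}$, then for almost every $t\le T$,
\[
\norm{\bw(t)}_1\le C\big(\norm{\nabla\bw(t)}_0+\delta^2+N(T)^2\big).
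\]
\end{lemma}

\begin{proof}
Fix $t$. Let $\bphi_0$ be divergence-free, with $\norm{\bphi_0}_0=1$ and Fourier support in $\abs{\bm\xi}\le1$. For $0\le t'\le t$ put
\[
\bphi(t')=e^{(t-t')\Delta}\bphi_0,\qquad\bpsi(t')=\mc C\bphi(t'),\qquad\kappa(t')=(1+t-t')^{-9/8}.
\]
The standard heat kernel bounds give
\[
\norm{\nabla\bphi}_{L^{12}}+\norm{\nabla^n\bphi}_{L^\infty}\le C_n\kappa\qquad(n\ge1).
\]
The seminorm $\abs{\cdot}_*$ ignores constants, so $\abs{\bphi}_*\le C\kappa$ and $\abs{D_t\bphi}_*\le C(1+\beta)\kappa$. Lemma \ref{corr} then gives, with $\bl=(1-\Delta)\bpsi$,
\begin{equation}\label{psib}
\norm{\bpsi}_1\le C\kappa,\quad[\bl]_{5/4}\le C\delta\kappa,\quad\norm{\p_{t'}\bpsi}_0\le C(1+\beta)\kappa,\quad[\p_{t'}\bl]_{9/4}\le C\delta(1+\beta)\kappa .
\end{equation}

We use $\Pi\bphi=\bphi-\bpsi$ as the test field in \eqref{weak} on $[0,t]$. Note that
\[
\p_{t'}\bphi+\Delta\bphi=0,\qquad\langle\bu,\bpsi\rangle_1=0,\qquad\bm F\cdot\bv_{\Pi\phi}=\langle\bB,\bphi\rangle_1=\bff(\bphi),
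\]
and that $\bu\cdot(\bu\cdot\nabla\Pi\bphi)=0$ on $\Sigma$. Since $\chi=1$ on the Fourier support of $\bphi_0$, we also have $\int_0^t\bff(\bphi)\,dt'=\int\bU(t)\cdot\bphi_0$. Hence
\begin{equation}\label{dual}
\int(\bu-\bU)(t)\cdot\bphi_0=\int\bu(t)\cdot\bpsi(t)-(\varrho-1)\int_\Sigma\bu(t)\cdot\Pi\bphi_0+\int_0^t(\mc J_1+\mc J_2+\mc J_3)\,dt',
\end{equation}
where
\[
\mc J_1=-\int\bu\cdot(\p_{t'}\bpsi+\bpsi),\quad\mc J_2=\int\bu\cdot\big(\bu\cdot\nabla(\bphi-\bpsi)\big),\quad\mc J_3=(\varrho-1)\int_\Sigma\bu\cdot\p_{t'}(\bphi-\bpsi).
\]

Write $\bu=\Ul+\bu'$ with $\bu'=\Uh-\mc C\bZ+\bw$. By \eqref{Uhi} and \eqref{CZ}, we have $\norm{\bu'}_m\le C\delta+\norm{\bw}_m$ for $0\le m\le3/4$. With \eqref{Ulo}, this gives $\abs{(1-\Delta)^{-1}\bu}_{9/4}\le C(\delta+\norm{\bw}_1)$. So, by \eqref{psib},
\[
\abs{\mc J_1}\le C\kappa\,\delta(1+\beta)(\delta+\norm{\bw}_1).
\]
By Lemma \ref{wake} and \eqref{L4},
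\[
\abs{\mc J_2}\le2\norm{\bu'}_0^2\norm{\nabla\bphi}_{L^\infty}+2\norm{\Ul}_{L^{24/11}}^2\norm{\nabla\bphi}_{L^{12}}+\norm{\bu}_{L^4}^2\norm{\bpsi}_1\le C\kappa\,(\delta+\norm{\bw}_1)^2 .
\]
By \eqref{crude}, \eqref{small} and \eqref{psib},
\[
\abs{\mc J_3}\le C\kappa\,\epsilon^{2/3}(1+\beta)(1+\norm{\bw}_1).
\]
In view of \eqref{beta}, all three terms are bounded by $C\kappa(\delta^2+\norm{\bw}_1^2)$. Summing over unit time intervals, the time integral in \eqref{dual} is at most $C(\delta^2+N(T)^2)$.

The first two terms on the right of \eqref{dual} are bounded by
\[
[\bl(t)]_{5/4}\abs{(1-\Delta)^{-1}\bu(t)}_{5/4}+C\epsilon^{2/3}\abs{\bu(t)}_0\le C\delta\big(\delta+\norm{\bw(t)}_0\big).
\]
Finally, $\bw=\bu-\bU+\mc C\bZ$ and $\norm{\mc C\bZ}_0\le C\delta^2$. Taking the supremum over $\bphi_0$, we see that the part of $\bw(t)$ with frequencies $\abs{\bm\xi}\le1$ has $L^2$ norm at most
\[
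C\big(\delta^2+N(T)^2+\delta\norm{\bw(t)}_0\big).
\]
The remaining part has $L^2$ norm at most $\norm{\nabla\bw(t)}_0$. Absorbing the term $C\delta\norm{\bw(t)}_0$ finishes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{comparison}}
Combine Lemmas \ref{relative} and \ref{low} with Young's inequality. We find $c_0>0$ such that the following holds for each fixed $K$, once $\epsilon$ is small. If $N(T)\le K\delta$ and the energy inequality holds from $t_1$, then
\begin{equation}\label{step}
\mc H(t)+c_0\int_{t_1}^t\norm{\bw}_1^2\,dt'\le\mc H(t_1)+C_K(t-t_1)\delta^4,\qquad t_1\le t\le T .
\end{equation}
Initially $\bw=-\Uh+\mc C\bZ$, so $\mc H(0)\le C_0\delta^2$. The constants $c_0$ and $C_0$ do not depend on $K$. Fix
\[
K^2=7C_0/c_0,\qquad L=\max(1,2\varrho/c_0),
\]
and take $\epsilon$ so small that $2LC_K\delta^2\le C_0$.

Suppose first that the strong energy inequality holds. We construct times $0=t_0<t_1<\cdots$ with $L\le t_{n+1}-t_n\le2L$, from each of which the energy inequality holds, such that
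\begin{equation}\label{induction}
\mc H(t_n)\le2^{-n}C_0\delta^2+2LC_K\delta^4,\qquad c_0\int_{t_n}^{t_{n+1}}\norm{\bw}_1^2\,dt'\le\mc H(t_n)+2LC_K\delta^4 .
\end{equation}
Note that the right side of the second inequality is at most $3C_0\delta^2$.

Assume that $t_0,\dots,t_n$ have been found. An interval of unit length overlaps at most two of the intervals between consecutive $t_i$, so $N(t_n)^2\le6C_0\delta^2/c_0<K^2\delta^2$. If $t_n\le T\le t_n+2L$ and $N(T)\le K\delta$, then \eqref{step} gives
\[
c_0\int_{t_n}^T\norm{\bw}_1^2\,dt'\le\mc H(t_n)+2LC_K\delta^4\le3C_0\delta^2 ,
\]
and so again $N(T)^2\le6C_0\delta^2/c_0<K^2\delta^2$. By the continuity of $N$, these bounds hold up to $T=t_n+2L$.

By Chebyshev's inequality, there is a set of positive measure of times $t\in[t_n+L,t_n+2L]$ at which
\[
\norm{\bw(t)}_1^2\le\frac2L\int_{t_n}^{t_n+2L}\norm{\bw}_1^2\,dt' .
\]
Let $t_{n+1}$ be such a time from which the energy inequality holds. Since $\mc H\le\frac\varrho2\norm{\bw}_1^2$, the choice of $L$ gives
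\[
\mc H(t_{n+1})\le\tfrac12\mc H(t_n)+LC_K\delta^4 .
\]
This closes the induction, and \eqref{induction} implies \eqref{west}.

For the existence statement, start with the solution of Theorem \ref{serre}. At each step choose $t_{n+1}$ by the Chebyshev condition alone. Then discard the solution after $t_{n+1}$, and continue it by Theorem \ref{serre} with initial data at $t_{n+1}$. The result is again a weak solution, and the energy inequality holds from each of $t_0,\dots,t_{n+1}$. The fields $\bU$ and $\bw$ at a given time depend only on the past, so the bounds already obtained on $[0,t_{n+1}]$ are unchanged. Since $t_n\to\infty$, this defines a global weak solution satisfying \eqref{induction}. \qed

\section{Proof of Lemma \ref{rotation}}\label{sec:rot}
We first replace the memory term $\Ul$ by a steady Oseen flow, and then evaluate the rotation that this flow induces.

By \eqref{west} and \eqref{beta},
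\begin{equation}\label{betaint}
\int_{t'}^t\beta\,dt''\le C\big(\delta^{1/2}+\delta(t-t')\big)\qquad\text{for }0\le t'\le t .
\end{equation}
Since $\bq_B=0$, Corollary \ref{cor}(ii) and \eqref{Zb} give
\begin{equation}\label{qZ}
\bq_{\Pi U}=\bq_{\Pi Z}=\mc Q\bZ+O(\delta^{3/2}).
\end{equation}
Fix $t$, and write $\bh$, $\bp$, $\bV$ for the values at time $t$. Let
\[
\bU^\infty=\int_0^\infty e^{\sigma\Delta}\chi(D)\,\bm\mu_{\bh-\sigma\bV,\,\bp}\,d\sigma=\frac{\chi(D)}{-\Delta-\bV\cdot\nabla}\,\bm\mu_{\bh,\bp}.
\]
This is the long-wave flow of a line force that has always translated with velocity $\bV$. We claim that
\begin{equation}\label{memory}
\norm{\nabla(\Ul(t)-\delta\bU^\infty)}_{L^\infty}\le C\big(\delta^{3/2}+\delta(1+t)^{-1}\big).
\end{equation}

By \eqref{kernel} and Corollary \ref{cor}(iii), replacing $\bff$ by $\delta\bm\mu$ in \eqref{duhamel} costs $C\delta^{3/2}$. Put $\sigma_0=\min(t,\delta^{-1/2})$. By \eqref{kernel} with $n=1$, the range $\sigma>\sigma_0$ in either integral contributes at most
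\[
C\delta(1+\sigma_0)^{-1}\le C\big(\delta^{3/2}+\delta(1+t)^{-1}\big).
\]
For $\sigma\le\sigma_0$, estimate \eqref{betaint} and the Lipschitz continuity of $\bV(\cdot)$ give
\[
\abs{\bp(t-\sigma)-\bp}\le C\delta^{1/2},\qquad\abs{\bh(t-\sigma)-\bh+\sigma\bV}\le C\delta^{1/2}(1+\sigma).
\]
The second derivatives of the kernel of $e^{\sigma\Delta}\chi(D)\mathbb P$ are bounded by $C(1+\sigma)^{-5/2}$. So the range $\sigma\le\sigma_0$ contributes at most $C\delta^{3/2}\int_0^\infty(1+\sigma)^{-3/2}d\sigma$. This proves \eqref{memory}.

The functional $\mc Q$ vanishes on constants, so $\abs{\mc Q\bz}\le C\norm{\nabla\bz}_{L^\infty}$. We also have $\abs{\mc Q\bz}\le C\abs{\bz}_{5/4}$ and $\norm{n_V(D)(\bff-\delta\bm\mu)}_{7/4}\le C\delta^{3/2}$. With \eqref{memory}, these give
\begin{equation}\label{Z0}
\mc Q\bZ=\delta\,\mc Q\bZ_0+O\big(\delta^{3/2}+\delta(1+t)^{-1}\big),\qquad\bZ_0:=n_V(D)\bm\mu+\bU^\infty=(\Gamma-\mc G)*\bm\mu .
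\end{equation}
Here $\mc G$ is as in Section \ref{sec:mob}, the convolution is taken with the vector measure $4\pi W\bg\,ds$ on the axis of the rod, and $\Gamma$ is the Oseen tensor, the kernel of $(-\Delta-\bV\cdot\nabla)^{-1}\mathbb P$.

It remains to show that $\mc Q\bZ_0=\bG(\bp)$. The Oseen tensor is given by \cite[Section VII.3]{GaldiBook}
\[
\Gamma=(\Id\Delta-\nabla\nabla)\Phi,\qquad\Phi=\frac1{4\pi\abs{\bV}}\int_0^{\gamma}E(\gamma')\,d\gamma',\qquad\gamma=\tfrac12\big(\abs{\bV}\abs{\bx}+\bV\cdot\bx\big).
\]
With $\hat\bx=\bx/\abs{\bx}$ and $\hat\bV=\bV/\abs{\bV}$, differentiation yields
\begin{equation}\label{oseen}
8\pi\abs{\bx}\,\Gamma(\bx)=2e^{-\gamma}\Id-E(\gamma)(\Id-\hat\bx\hat\bx^{\rm T})+\big(E(\gamma)-e^{-\gamma}\big)\frac{(\hat\bx+\hat\bV)(\hat\bx+\hat\bV)^{\rm T}}{1+\hat\bx\cdot\hat\bV}.
\end{equation}
The last term is understood to be zero when $\hat\bx=-\hat\bV$. In particular $\Gamma-\mc G$ is bounded near the origin and continuous elsewhere, so $\bZ_0$ may be evaluated on the axis by direct integration.

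For any bounded function $k$,
\[
\int_{-1}^1\!\int_{-1}^1s\,k(s-s')\,ds'\,ds=\frac12\int_0^2(2-\sigma)\,\sigma\,\big(k(\sigma)-k(-\sigma)\big)\,d\sigma .
\]
The kernel $\mc G$ is even and therefore drops out. We obtain
\begin{equation}\label{QZ0}
\mc Q\bZ_0=\frac34\int_0^2(2-\sigma)\,\sigma\,(\Id-\bp\bp^{\rm T})\big(\Gamma(\sigma\bp)-\Gamma(-\sigma\bp)\big)\,4\pi W\bg\,d\sigma .
\end{equation}
At $\bx=\pm\sigma\bp$ we have $\gamma=\gamma_\pm$ and $1+\hat\bx\cdot\hat\bV=1\pm\lambda$. Since $W\bg=(\Id-\frac12\bp\bp^{\rm T})\bV$,
\[
(\pm\bp+\hat\bV)\cdot W\bg=\abs{\bV}(1\pm\lambda)\big(1\mp\tfrac\lambda2\big),\qquad(\Id-\bp\bp^{\rm T})\bV=W(\bg-\zeta\bp).
\]
Inserting these into \eqref{oseen} gives
\[
\sigma(\Id-\bp\bp^{\rm T})\,\Gamma(\pm\sigma\bp)\,4\pi W\bg=\frac W2\Big(e^{-\gamma_\pm}\mp\frac\lambda2\big(E(\gamma_\pm)-e^{-\gamma_\pm}\big)\Big)(\bg-\zeta\bp).
\]
Thus \eqref{QZ0} equals $-\Omega(\zeta)(\bg-\zeta\bp)=\bG(\bp)$. With \eqref{qZ} and \eqref{Z0}, this proves Lemma \ref{rotation}. \qed

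\section{The approach to broadside fall}\label{sec:law}
\begin{proof}[Proof of Lemma \ref{sign}]
The function $E$ is entire, so $\Omega$ is smooth. Replacing $\zeta$ by $-\zeta$ changes the sign of $\lambda$ and exchanges $\gamma_+$ and $\gamma_-$, so $\Omega$ is odd.

For $\gamma>0$ we have $E(\gamma)=\int_0^1e^{-\theta\gamma}d\theta>e^{-\gamma}$. If $\zeta>0$ and $\sigma>0$, then $\lambda>0$ and $\gamma_+>\gamma_-\ge0$, so the bracket in \eqref{Omega} is positive. At $\zeta=0$, the derivative of that bracket with respect to $\zeta$ is
\[
2\sigma We^{-\gamma}+2\big(E(\gamma)-e^{-\gamma}\big)>0,\qquad\gamma=\sigma W/2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider any solution satisfying \eqref{west}. Lemma \ref{comparison} shows that this covers all the solutions in the statement. Put $\bm E=\dot\bp-\delta\bG(\bp)$. By Lemma \ref{rotation} and Corollary \ref{cor}(i),
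\[
\abs{\bm E}\le C\big(\delta^{3/2}+\delta(1+t)^{-1}+\delta^{-1/2}\norm{\bw}_1\big).
\]
By \eqref{west}, the integral of $\norm{\bw}_1$ over any interval of length $1/\delta$ is at most $C\delta$. Since $\delta\log(1+1/\delta)\le C\delta^{1/2}$, the first bound in \eqref{main1} follows. The second follows from \eqref{betaint}. The field $\bG$ is Lipschitz, so Gronwall's inequality gives (i).

For (ii), let $\zeta(t)=\bp(t)\cdot\bg$, $\bar\zeta(\tau)=\bar\bp(\tau)\cdot\bg$ and $S(\zeta)=(1-\zeta^2)\Omega(\zeta)$. Then
\[
\dot\zeta=-\delta S(\zeta)+\bm E\cdot\bg,\qquad\frac{d\bar\zeta}{d\tau}=-S(\bar\zeta).
\]
By Lemma \ref{sign}, $S(\zeta)/\zeta\ge c>0$ on $[-\zeta_0,\zeta_0]$, so $\abs{\bar\zeta(\tau)}\le e^{-c\tau}$. There are also $\zeta_1,c_1>0$ such that $S'\ge c_1$ on $[-2\zeta_1,2\zeta_1]$. Choose $\tau_0$ with $e^{-c\tau_0}\le\zeta_1$.

By (i), the difference $d(t)=\abs{\zeta(t)-\bar\zeta(\delta t)}$ is at most $C\delta^{1/2}$ up to time $\tau_0/\delta$. After that time, and for as long as $d\le\zeta_1$, we have $\dot d\le-c_1\delta d+\abs{\bm E}$ almost everywhere. Splitting time into intervals of length $1/\delta$ and using \eqref{main1}, we get
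\[
d(t)\le C\delta^{1/2}+\int_{\tau_0/\delta}^te^{-c_1\delta(t-t')}\abs{\bm E}\,dt'\le C_2\delta^{1/2}.
\]
If $C_2\delta^{1/2}<\zeta_1$, this bound persists for all time, which proves \eqref{main2}. Otherwise \eqref{main2} holds after enlarging $C_2$, since $d\le2$. The last claim follows from $\abs{\bar\zeta(\tau)}\le e^{-c\tau}$.
\end{proof}

\begin{remark}
The integral \eqref{Omega} can be evaluated. Let $X_\pm=\abs{\bV}(1\pm\lambda)$ and ${\rm Ein}(X)=\int_0^XE(\gamma)\,d\gamma$. Then
\[
\Omega=\frac{3W}2\bigg[\frac{1-E(X_-)}{X_-}-\frac{1-E(X_+)}{X_+}+\frac\lambda2\sum_\pm\frac{{\rm Ein}(X_\pm)-2+2E(X_\pm)}{X_\pm}\bigg].
\]
This is the form in which the torque of \cite{KC} is usually written, here divided by the rotational resistance $8\pi\delta/3$. For small $W$ it reduces to $\Omega=\frac54W^2\zeta+O(W^3)$. The profile $a$ and the density $\varrho$ do not enter the law.
\end{remark}

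\appendix
\section{Proof of Lemma \ref{ext}}\label{app}
Take $\bh=0$. Let $\vartheta$ be a smooth cutoff, compactly supported in $\mc O$ and equal to one near the closed ball of radius $2$. The function $\nabla\vartheta\cdot\bz$ has mean zero and is compactly supported in the annulus $2<\abs{\bx}<3$. Let ${\rm Bog}$ be the Bogovskii right inverse of the divergence on this annulus, which maps mean-zero functions in $H^1_0$ boundedly into $H^2_0$ \cite[Section III.3]{GaldiBook}. Then
\[
\bz^\sharp=\vartheta\bz-{\rm Bog}(\nabla\vartheta\cdot\bz)
\]
is divergence-free, equals $\bz$ on $\Sigma$, and satisfies $\norm{\bz^\sharp}_m\le C\abs{\bz}_m$ for $1\le m\le2$.

Split $\bz^\sharp=\bz_1+\bz_2$, where $\bz_1$ contains the frequencies $\abs{\bm\xi}\le\epsilon^{-1/4}$. Then $\norm{\bz_2}_1\le C\epsilon^{1/16}\abs{\bz}_{5/4}$. In the coordinates $(s,\by)$, the embedding $H^{5/4}(\R^2)\subset L^\infty$ gives
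\begin{align*}
M_0&:=\sup_{\by}\norm{\bz_1(\cdot,\by)}_{L^2(\R)}\le C\abs{\bz}_{5/4},\\
M_1&:=\sup_{\by}\norm{\nabla\bz_1(\cdot,\by)}_{L^2(\R)}\le C\epsilon^{-1/4}\abs{\bz}_{5/4}.
\end{align*}
With $r=\abs{\by}$, the potential $\bpsi=\bpsi[\bz_1]$ of \eqref{potential} satisfies
\[
\norm{\bpsi(\cdot,\by)}_{L^2(\R)}\le rM_0,\qquad\norm{\nabla\bpsi(\cdot,\by)}_{L^2(\R)}\le C(M_0+rM_1).
\]

Choose a logarithmic cutoff $\eta(r)\in[0,1]$, equal to $1$ for $r\le\epsilon$ and to $0$ for $r\ge\epsilon^{1/2}$, with $\abs{\eta'}\le C\delta/r$ and $\abs{\eta''}\le C\delta/r^2$. The field
\[
\widetilde\bz_1={\rm curl}(\eta\bpsi)=\eta\bz_1+\nabla\eta\times\bpsi
\]
is divergence-free, equals $\bz_1$ on $\Sigma$, and vanishes for $r\ge\epsilon^{1/2}$. It satisfies
\[
\norm{\widetilde\bz_1(\cdot,\by)}_{L^2(\R)}+\norm{\nabla\widetilde\bz_1(\cdot,\by)}_{L^2(\R)}\le C\Big(M_0+M_1+\frac{\delta M_0}r\mathbf 1_{r\ge\epsilon}\Big).
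\]
Squaring and integrating over $r\le\epsilon^{1/2}$, we obtain
\[
\norm{\widetilde\bz_1}_1^2\le C\big(\epsilon(M_0+M_1)^2+\delta M_0^2\big)\le C\delta\abs{\bz}_{5/4}^2 .
\]
The field $\widetilde\bz=\widetilde\bz_1+\bz_2$ has the required properties. \qed

\end{document}
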